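\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zp}{\mathbb Z/p\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Freiman's $3k-4$ theorem modulo a prime, up to density $1/15$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be prime and let $A\subset\Zp$ satisfy $|A|\le p/15$ and $|A+A|\le 3|A|-4$. We prove that $A$ lies in an arithmetic progression with at most $|A+A|-|A|+1$ terms. In this full doubling range the result was known only for $|A|$ up to about $10^{-215}p$, and the conjectured threshold is about $p/4$. The proof is algebraic and uses no estimates for exponential sums. We deduce a version in which only boundedly many translates of $A$ are assumed to have small union.
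\end{abstract}

\maketitle

\section{Introduction}

Freiman's $3k-4$ theorem \cite{Fr} says that a set $A$ of $k$ integers with $|A+A|=2k-1+r$ and $r\le k-3$ lies in an arithmetic progression with at most $k+r$ terms. The \emph{$3k-4$ conjecture} asserts that the same holds in $\Zp$, for $p$ prime, whenever $p\ge 2k+2r+2$. See \cite[Chapter 19]{G1} and \cite{G2} for its history and finer forms. For $r=k-3$ it allows densities up to about $1/4$, and there are counterexamples with $p=4k-5$ \cite{CSS,G2}. We prove the following.

\begin{theorem}\label{main}
Let $p$ be prime and let $A\subset\Zp$ have $k$ elements, with $A+A\ne\Zp$. Suppose that
\[
|A+A|=2k-1+r\le 3k-4\qquad\text{and}\qquad p\ge 5k+10r-3 .
\]
Then $A$ lies in an arithmetic progression with at most $k+r$ terms. In particular, this conclusion holds whenever $|A+A|\le 3k-4$ and $k\le p/15$.
\end{theorem}

The bound $3k-4$ and the length $k+r$ are best possible, as they are in $\Z$. Earlier results trade the doubling constant against the density. In the table, additive constants are suppressed.

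\begin{center}
\begin{tabular}{lccc}
 & $|A+A|/k$ up to & $k/p$ up to & $k/p$ in Theorem \ref{main}\\ \hline
Freiman \cite{Fr} & $2.4$ & $1/35$ & $1/9$\\
R\o dseth \cite{R} & $2.4$ & $1/10.7$ & $1/9$\\
Candela--Serra--Spiegel \cite{CSS} & $2.48$ & $10^{-10}$ & $1/9.8$\\
Lev--Shkredov \cite{LSh} & $2.59$ & $0.0045$ & $1/10.9$\\
Lev--Serra \cite{LSe} & $2.7652$ & $1.25\cdot10^{-6}$ & $1/12.7$\\
Green--Ruzsa \cite{GR} & $3$ & $10^{-215}$ & $1/15$
\end{tabular}
\end{center}

Theorem \ref{main} does not settle the conjecture, since the range $2k+2r+2\le p<5k+10r-3$ remains open in general. Parts of that range are known when the doubling is close to $2$. Candela, Gonz\'alez-S\'anchez and Grynkiewicz \cite{CGG} treat doubling $2.136$ with $|A+A|\le 3p/4$. Grynkiewicz \cite{G2}, improving on Serra and Z\'emor \cite{SZ}, treats doubling $2.01$ at the conjectured density, and also allows distinct summands.

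Bollob\'as, Leader and Tiba showed that, when $r/k$ is sufficiently small, it is enough to control the sums of $A$ with boundedly many elements. They did this in $\Z$ \cite{BLT1} and in $\Zp$ \cite{BLT2}, for distinct summands as well. For a single set, Theorem \ref{main} extends this phenomenon to every doubling constant below $3$.

\begin{corollary}\label{few}
For every $\varepsilon\in(0,1)$ there is $c$ with the following property. Let $A\subset\Zp$ have $k$ elements, where $c\le k\le p/15$, and let $r\le(1-\varepsilon)k$. If $|A+T|\le 2k-1+r$ for every $T\subset A$ with $|T|\le c$, then $A$ lies in an arithmetic progression with at most $k+(1+\varepsilon)r$ terms.
\end{corollary}

\subsection*{The method}
Let $U$ be the span of the monomials $X^a$, $a\in A$, viewed as functions on the $p$th roots of unity. It maps these roots to $p$ points of projective space. We look for a monomial curve of low degree through the points, and find it from its tangent direction.

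A generic triple in $U$ lies in a subspace $K$ with small square, and the triple generates that square (Section 3). Reduction modulo $p$ shows that $K$ has at most one tangent direction at a point (Section 4). If there were no tangent, a $3\times3$ determinant would produce a function of degree five supported on one point, which forces $p\le 5k+10r-4$ (Section 5). Uniqueness of the tangent then shows that it comes from a map $A\to\Z$ (Section 6). This map places $A$ in a short progression (Section 7).

Replacing sumsets by products of subspaces is an established idea; see \cite{BSZ,CZ}. The geometric picture is that of Castelnuovo theory \cite{H}. The proof of Theorem \ref{main} quotes the Cauchy--Davenport theorem and two other classical results.

\begin{itemize}
\item \emph{Chebotar\"ev's theorem}, which Tao \cite{T} applied to sumsets: every square submatrix of $(e^{2\pi i ab/p})_{a,b\in\Zp}$ is invertible.
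\item \emph{The general position theorem} \cite[Chapter III, \S1]{ACGH}: for $k\ge3$, a general hyperplane meets an irreducible nondegenerate curve of degree $\ell$ in $\mathbb P^{k-1}(\C)$ in $\ell$ distinct points, any $k-1$ of which are linearly independent.
\end{itemize}

\section{Setting}

In Sections 2--7, $A$ satisfies the hypotheses of Theorem \ref{main}. By Cauchy--Davenport, $r\ge0$. Hence $k\ge3$ and $p>2k-1$.

Let $L=\C(t)$, let $\Gamma\subset\C$ be the set of $p$th roots of unity, and let
\[
\cA=L[X]/(X^p-1),
\]
which is the algebra of functions $\Gamma\to L$. Subspaces and dimensions are over $L$ unless stated otherwise. For subspaces $V,V'$, we write $VV'$ for the span of all products, and $V^2=VV$. For $D\subset\Gamma$, let $V(-D)$ be the space of elements of $V$ that vanish on $D$, and put $V_0=V(-\{1\})$. Let
\[
U=\spn{X^a:a\in A},\qquad\text{so that}\qquad \dim U=k,\quad \dim U^2=2k-1+r .
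\]
For triples $h,v\in\cA^{\oplus3}$, put $h\cdot v=h_1v_1+h_2v_2+h_3v_3$, and let $\spn h$ be the span of $h_1,h_2,h_3$. The space of \emph{relations} of $h$ in $V$ is
\[
R(h,V)=\{v\in V^{\oplus3}:h\cdot v=0\}.
\]
It has dimension $3\dim V-\dim\spn hV$.

\subsection*{$F$-rational subspaces}
The variable $t$ lets us make generic choices without losing the symmetry between the points of $\Gamma$. Put
\[
F=\C(t^p),\qquad \cA_F=F[tX]=\bigoplus_{j=0}^{p-1}F\,(tX)^j .
\]
Then $\cA=\cA_F\otimes_FL$, and evaluation at $X=1$ is an isomorphism $\cA_F\to L$. Call a subspace $V$ \emph{$F$-rational} if it is spanned by $V_F=V\cap\cA_F$. The space $U$ is $F$-rational, and so are products of $F$-rational subspaces.

For $\zeta\in\Gamma$, the ring automorphism $t\mapsto\zeta t$, $X\mapsto\zeta^{-1}X$ fixes $\cA_F$. These automorphisms preserve every $F$-rational subspace and permute the points of $\Gamma$ transitively. We call them the \emph{symmetries}.

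If $f\in\cA_F$ is nonzero, its nonzero coefficients have $t$-adic orders that are distinct modulo $p$. So one term dominates, and
\[
f/f(1)\equiv X^b\pmod t ,
\]
where $b$ is the order of $f(1)$ modulo $p$. We call $b$ the \emph{leading exponent} of $f$.

\begin{lemma}\label{mds}
Let $V$ be $F$-rational of dimension $n$. Then the nonzero elements of $V_F$ have exactly $n$ leading exponents, and evaluation at any $n$ points of $\Gamma$ is an isomorphism $V\to L^n$.
\end{lemma}

\begin{proof}
Let $B$ be the set of leading exponents. Elements with distinct leading exponents are independent, so $|B|\le n$. If $|B|<n$, some nonzero $f\in V_F$ would have coefficient zero at $X^b$ for every $b\in B$, which is absurd. Thus $V$ has a basis congruent to $(X^b)_{b\in B}$ modulo $t$. By Chebotar\"ev's theorem, its evaluation matrix at any $n$ points is invertible modulo $t$.
\end{proof}

\subsection*{Generic triples}
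Call $g\in U^{\oplus3}$ \emph{generic} if its $3k$ coefficients are algebraically independent over $\Q$, and let $\Q(g)$ be the field they generate. Any matrix whose entries are $\Q$-linear in the coefficients of a triple attains its maximal rank at a generic triple. Also, $g_1$ has no zero on $\Gamma$.

We fix a generic triple $g$ with $g_1,g_2,g_3\in U_F$. Such triples exist with any prescribed leading exponents $a_1,a_2,a_3\in A$. Indeed, lift each $a_i$ to a nonnegative integer and take $g_i=\sum_j c_{ij}(tX)^j$. Here $j$ runs over the integers in $[a_i,a_i+p)$ with residue in $A$, and the $c_{ij}\in\C$ are algebraically independent. Put
\[
N=\dim R(g,U)\ \ge\ 3k-|A+A|\ \ge\ 4 .
\]

\section{A subspace whose square is generated by $g$}

We use an observation of Flanders \cite{Fl}. Suppose that $h$ maximises $\dim\spn hV$ among triples in $V$. Then
\begin{equation}\label{flanders}
v_jV\subset\spn hV\qquad\text{for all }v\in R(h,V)\text{ and }j=1,2,3 .
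\end{equation}
To see this, suppose that $x\cdot v\notin\spn hV$ for some $x\in V^{\oplus3}$. Choose triples $w^{(i)}$ such that the elements $h\cdot w^{(i)}$ form a basis of $\spn hV$. For all but finitely many $s\in L$, the elements $(h+sx)\cdot w^{(i)}$ and $(h+sx)\cdot v=s\,x\cdot v$ are independent. This contradicts maximality.

\begin{lemma}\label{closure}
There is an $F$-rational subspace $K$, with $\spn g\subset K\subset U$, such that
\[
KU=\spn gU,\qquad K^2=\spn gK,\qquad \dim K^2\le 3\dim K-4 .
\]
It is obtained from $g$ by linear algebra over $\Q(g)$, with no further choices.
\end{lemma}

\begin{proof}
Starting with $V=U$, repeatedly replace $V$ by
\[
V'=\{x\in V: xV\subset\spn gV\},
\]
and let $K$ be the space at which this process stabilises. Each space contains $\spn g$. Since $V'$ is the kernel of $V\to\mathrm{Hom}(V,\cA/\spn gV)$, each space is $F$-rational and has a basis with coefficients in $\Q(g)$. The first step gives $KU=\spn gU$, and stabilisation gives $K^2=\spn gK$.

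We claim that at each stage $\dim R(h,V)\ge N$ for all $h\in V^{\oplus3}$. This holds for $U$ because $g$ is generic. Suppose it holds for $V$. As $R(g,V)\subset R(g,U)$, we have $\dim R(g,V)=N$, so $g$ maximises $\dim\spn gV$ among triples in $V$. The triples $h$ in $V'$ with $\dim\spn hV=\dim\spn gV$ form a nonempty Zariski open set. For such $h$ we have $\spn hV=\spn gV$, so \eqref{flanders} gives $R(h,V)=R(h,V')$. Thus $\dim R(h,V')\ge N$. This is a closed condition, so it holds for every triple $h$ in $V'$.

The claim gives $\dim K^2=\dim\spn gK\le3\dim K-N$.
\end{proof}

From now on $n=\dim K$, so $3\le n\le k$. Let $B\subset A$ be the set of the $n$ leading exponents of $K_F$. It contains the leading exponents of $g_1,g_2,g_3$.

\section{Uniqueness of the tangent}

Let $V$ be $K$ or $U$. A \emph{$(K,V)$-tangent} is a linear map $\partial:V\to L$ such that, for $x_i\in K$ and $y_i\in V$,
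\begin{equation}\label{tangent}
\sum_i x_iy_i=0\quad\Longrightarrow\quad\sum_i\bigl(\partial(x_i)\,y_i(1)+x_i(1)\,\partial(y_i)\bigr)=0 .
\end{equation}
The $(K,V)$-tangents form a vector space, which contains the evaluation map $\ev:x\mapsto x(1)$.

The next lemma is a first-order analogue of Freiman's bound $|S+S|\ge3|S|-3$ for two-dimensional sets.

\begin{lemma}\label{firstorder}
Let $\kappa$ be a field of characteristic $p$, and let $\psi:B\to\kappa$ be a function that is not affine, that is, not of the form $b\mapsto\alpha b+\beta$. Let $\nu$ be the number of $s\in B+B$ such that $\psi(b)+\psi(b')$ is not constant on the pairs with $b+b'=s$. Then $|B+B|+\nu\ge3n-3$.
\end{lemma}

\begin{proof}
The number $|B+B|+\nu$ is the dimension of the space of functions on $B\times B$ of the form
\[
\phi(x+y)+\phi'(x+y)\bigl(\psi(x)+\psi(y)\bigr).
\]
Write $\psi$ as a polynomial of degree $d$, where $2\le d\le n-1$. Filter the algebra of functions on $B\times B$ by polynomial degree. Its associated graded algebra is $\kappa[x,y]/(x^n,y^n)$. It therefore suffices to show that the following $3n-3$ forms are independent in that algebra:
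\[
(x+y)^s\quad(0\le s\le2n-2),\qquad (x+y)^{s-d}(x^d+y^d)\quad(d\le s\le d+n-3).
\]
The forms of the first kind are nonzero because $p>2n-2$. It remains to compare the two forms of degree $s$, for $d\le s\le d+n-3$.

Put $j=\max(0,s-n+1)$. Then $j+1<d$ and $j\le s-d$. The monomials $x^{s-j}y^j$ and $x^{s-j-1}y^{j+1}$ are nonzero in the quotient, and neither is divisible by $y^d$. The coefficients of the two forms at these monomials have determinant
\[
\binom{s-d}{j}\binom{s}{j+1}-\binom{s-d}{j+1}\binom sj=\frac{d}{j+1}\binom{s-d}{j}\binom sj .
\]
This is nonzero in $\kappa$, since $s<p$.
\end{proof}

\begin{proposition}\label{unique}
\begin{enumerate}
\item[(a)] The space of $(K,K)$-tangents has dimension at most $2$.
\item[(b)] Let $\psi:A\to\Z$. If the linear map $X^a\mapsto\psi(a)$ restricts to a $(K,K)$-tangent, then $\psi\bmod p$ is affine on $B$.
\end{enumerate}
\end{proposition}

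\begin{proof}
For $b\in B$ choose $f_b\in K_F$ with leading exponent $b$, and put $e_b=f_b/f_b(1)\equiv X^b\pmod t$. Identify a tangent $\partial$ with the vector $(\partial e_b)_{b\in B}\in L^B$.

For any valued field, the integral vectors in a subspace of a coordinate space reduce to a subspace of the same dimension over the residue field. (Row reduce with respect to a maximal minor of least valuation.) Apply this to the space of tangents, first for the $t$-adic valuation of $L$, and then for an extension of the $p$-adic valuation to $\C$, with residue field $\kappa$. We obtain a subspace of $\kappa^B$ of the same dimension. Both parts follow once we show that every $\bar\psi$ in this subspace is affine.

Let $\bar\psi$ be the reduction of $\psi\in\C^B$, which is the reduction of a tangent $\partial$. By \eqref{tangent}, there is an $F$-linear map $(K^2)_F\to L\oplus L$ with
\[
f_bf_{b'}\longmapsto f_b(1)f_{b'}(1)\,\bigl(1,\ \partial e_b+\partial e_{b'}\bigr).
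\]
For each $s\in B+B$, choose two pairs $(b,b')$ with sum $s$ and different values of $\bar\psi(b)+\bar\psi(b')$ if possible, and one pair with sum $s$ otherwise. For fixed $s$, the vectors $(1,\psi(b)+\psi(b'))$ of the chosen pairs are independent over $\C$. So any nontrivial $F$-linear combination of their images is nonzero and has $t$-adic order congruent to $s$ modulo $p$.

It follows that the images of all the chosen pairs are independent over $F$. Hence $|B+B|+\nu\le\dim K^2\le3n-4$, where $\nu$ refers to $\bar\psi$. By Lemma \ref{firstorder}, $\bar\psi$ is affine.
\end{proof}

\section{Existence of a tangent}

We first find a triple that vanishes at one point and still generates as much as it can.

\begin{lemma}\label{basepoint}
There are $h\in K_0^{\oplus3}$ and $v\in R(h,K)$ such that $\spn hK=(K^2)_0$ and $v(1)\ne0$.
\end{lemma}

\begin{proof}
By the symmetries, it suffices to prove this with $1$ replaced by some $P\in\Gamma$.

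We have $\spn gK=K^2$ and $\dim g_1K=n$. So there is a subspace $S=K\oplus S'$ of $K^{\oplus3}$, with $S'\subset K^{\oplus2}$, on which $v\mapsto g\cdot v$ is an isomorphism onto $K^2$. Fix bases, and for $h\in K^{\oplus3}$ let $\Phi(h)$ be the determinant of
\[
\mu_h:S\to K^2,\qquad v\mapsto h\cdot v .
\]
Then $\Phi(g)\ne0$. The polynomial $\Phi$ is homogeneous of degree $n$ in $h_1$, and of degree $\dim K^2-n\le2n-4$ in $(h_2,h_3)$.

We build a set $D\subset\Gamma$ one point at a time, keeping $\Phi(\,\cdot\,,g_2,g_3)$ nonzero on $K(-D)$. While $|D|\le n-2$, Lemma \ref{mds} shows that the spaces $K(-(D\cup\{Q\}))$, for $Q\notin D$, are distinct hyperplanes of $K(-D)$. There are $p-|D|>n$ of them, and a nonzero form of degree $n$ vanishes on at most $n$ hyperplanes. So we can continue until $|D|=n-1$. Then $K(-D)$ is spanned by one element $h_1$, and $\Phi(h_1,g_2,g_3)\ne0$.

Fix this $h_1$. By column operations, $\Phi(h_1,h_2,h_3)$ depends only on $h_2$ and $h_3$ modulo $h_1$. It is thus a nonzero polynomial in the independent variables $h_2(P),h_3(P)$, $P\in D$. It vanishes when $h_2(P)=h_3(P)=0$, since the image of $\mu_h$ then lies in the hyperplane $K^2(-\{P\})$. Its degree is less than $2|D|$. So one of its monomials has degree exactly $1$ in the pair $(h_2(P),h_3(P))$, for some $P\in D$.

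Consequently there are triples $h,x\in K^{\oplus3}$ with $h(P)=0$ such that $s\mapsto\det(\mu_h+s\mu_x)$ has a simple zero at $s=0$. This means that $\mu_h$ has a one-dimensional kernel $\spn v$, and that $x\cdot v$ is not in its image. The image must then be all of $K^2(-\{P\})$. Hence $(x\cdot v)(P)\ne0$, and so $v(P)\ne0$.
\end{proof}

\begin{lemma}\label{growth}
We have $\dim K^3U^2\le5k+10r-4$.
\end{lemma}

\begin{proof}
By Lemma \ref{mds}, there is a nonzero $u\in U$ vanishing at $k-1$ given points, and it is unique up to scaling. If $a\in A$ and $ux=X^ay$ with $x,y\in U$, then $y$ vanishes at those points, so $y=cu$ for some $c\in L$. Now $x-cX^a$ vanishes at the other $p-k+1\ge k$ points, so it is zero. Thus $\dim(uU+X^aU)=2k-1$. By genericity, $\dim(g_1U+g_2U)\ge2k-1$.

Put $M_0=L$, $M_1=U$, $M_2=U^2$, and $M_j=\spn gM_{j-1}$ for $j\ge3$. Since $KU=\spn gU$, we have $K^3U^2=M_5$. Let $Y_0=L$, and for $j\ge1$ let $Y_j$ be a complement of $g_1M_{j-1}+g_2M_{j-1}$ in $M_j$. Then $\dim Y_1=k-2$ and $\dim Y_2\le r$. For $j\ge3$,
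\[
M_j=g_1M_{j-1}+g_2M_{j-1}+g_3Y_{j-1},
\]
so $\dim Y_j\le r$ as well. Finally, $M_5=\sum_{j=0}^5\spn{g_1,g_2}^{5-j}Y_j$. Therefore
\[
\dim M_5\le6+5(k-2)+(4+3+2+1)r=5k+10r-4 .\qedhere
\]
\end{proof}

The next proposition is the only place where the hypothesis $p\ge5k+10r-3$ is used.

\begin{proposition}\label{exist}
There is a $(K,U)$-tangent that does not vanish identically on $K_0$.
\end{proposition}

\begin{proof}
Choose $e\in K$ with $e(1)=1$. We claim that $eK_0\not\subset K_0U_0$.

Suppose otherwise, and take $h,v$ from Lemma \ref{basepoint}. Since $eK_0\subset(K^2)_0=\spn hK$, we have
\[
e^2h_i\in eK_0U_0\subset\spn hKU_0\qquad(i=1,2,3).
\]
Elements of $KU_0$ vanish at $1$. So for each $i$ there is a relation in $R(h,KU)$ whose value at $1$ is the $i$th unit vector. As $v(1)\ne0$, we can choose two of these relations, $u$ and $u'$, such that the function
\[
\Delta=\det(v,u,u')\in K\cdot KU\cdot KU=K^3U^2
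\]
is nonzero at $1$.

Let $Q\in\Gamma\setminus\{1\}$. By Lemma \ref{mds}, some element of $(K^2)_0=\spn hK$ is nonzero at $Q$, so $h(Q)\ne0$. The vectors $v(Q),u(Q),u'(Q)$ are all orthogonal to $h(Q)$, and hence $\Delta(Q)=0$.

Thus $K^3U^2$ contains the indicator function of the point $1$. By the symmetries it contains the indicator function of every point, so it has dimension $p$. This contradicts Lemma \ref{growth} and proves the claim.

Now choose a linear functional $\lambda$ on $KU$ that vanishes on $K_0U_0$ but not on $eK_0$. Define $\partial$ on $U=Le\oplus U_0$ by $\partial e=\lambda(e^2)/2$ and $\partial y=\lambda(ey)$ for $y\in U_0$. Then
\[
\lambda(xy)=\partial(x)\,y(1)+x(1)\,\partial(y)\qquad(x\in K,\ y\in U),
\]
so $\partial$ is the required tangent.
\end{proof}

\section{The tangent is integral}

So far the tangent could depend on $g$. We show that it does not, by differentiating with respect to $g$.

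A derivation $\delta$ of the field $L$ acts on $\cA$ coefficientwise. It preserves $U$ and $U_0$, and commutes with evaluation at $1$. Since $L$ has characteristic zero, the values of $\delta$ on any set that is algebraically independent over $\Q$ can be prescribed freely.

\begin{proposition}\label{integral}
There is a nonconstant $\psi:A\to\Z$ such that $X^a\mapsto\psi(a)$ is a $(K,U)$-tangent.
\end{proposition}

\begin{proof}
The conditions \eqref{tangent} are linear equations over $\Q(g)$ in the values $\partial X^a$. So we may take the tangent $\partial$ of Proposition \ref{exist} to have all these values in $\Q(g)$.

Let $\delta$ be a derivation of $L$, and define an $L$-linear map $\partial':U\to L$ by $\partial'x=\delta(\partial x)-\partial(\delta x)$. We check that $\partial'$ restricts to a $(K,K)$-tangent. Let $\sum x_iy_i=0$ with $x_i,y_i\in K$. Then $\sum\bigl((\delta x_i)y_i+x_i(\delta y_i)\bigr)=0$, and each term here is a product of an element of $K$ with an element of $U$. By \eqref{tangent},
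\[
\sum_i\bigl(\partial(\delta x_i)\,y_i(1)+(\delta x_i)(1)\,\partial y_i+\partial x_i\,(\delta y_i)(1)+x_i(1)\,\partial(\delta y_i)\bigr)=0 .
\]
Subtract this from the result of applying $\delta$ to $\sum\bigl(\partial x_i\,y_i(1)+x_i(1)\,\partial y_i\bigr)=0$. We get $\sum\bigl(\partial'x_i\,y_i(1)+x_i(1)\,\partial'y_i\bigr)=0$, as required.

The maps $\ev$ and $\partial$ are independent on $K$. By Proposition \ref{unique}(a), $\partial'$ is a linear combination of them on $K$. Therefore
\begin{equation}\label{star}
w\in K_0,\quad\partial w=0\qquad\Longrightarrow\qquad\partial(\delta w)=0\ \text{ for every derivation }\delta .
\end{equation}

Use coordinates on $U_0$ with respect to a basis of the form $X^a-X^{a_0}$, and put
\[
x=g_2-\frac{g_2(1)}{g_1(1)}\,g_1,\qquad y=g_3-\frac{g_3(1)}{g_1(1)}\,g_1 .
\]
Both lie in $K_0$. The $2k-2$ coordinates of $x$ and $y$, the $k$ coefficients of $g_1$, and the values $g_2(1),g_3(1)$ generate $\Q(g)$. So these $3k$ elements are algebraically independent. In particular $\delta y$ can be any element of $U_0$, and \eqref{star} shows that $\partial y\ne0$.

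Let $s=-\partial x/\partial y\in\Q(g)$ and $w=x+sy$. Then $w\in K_0$ and $\partial w=0$. If the coordinates of $w$ were algebraically independent, we could arrange $\delta w=y$, contrary to \eqref{star}. Hence $f(w)=0$ for some irreducible polynomial $f$ over $\Q$ in $k-1$ variables.

The polynomial $f(x+Sy)$ is irreducible in $\Q[x,y,S]$, because $x\mapsto x+Sy$ is an automorphism of that ring. Its degree in $S$ is $\deg f$. By Gauss's lemma it is irreducible in $\Q(g)[S]$. But it has the root $s\in\Q(g)$, so $\deg f=1$.

Let $\varphi$ be the linear part of $f$. Given $z\in U_0$, choose $\delta$ with $\delta x=z$ and $\delta y=0$, so that $\delta w=z+(\delta s)y$. This element is killed by $\varphi$, because $f(w)=0$. It is killed by $\partial$, by \eqref{star}. Since $\varphi(y)\neq0$, we obtain
\[
\partial z=\frac{\partial y}{\varphi(y)}\,\varphi(z)\qquad(z\in U_0).
\]
After rescaling $\partial$ and adding a multiple of $\ev$, all the values $\partial X^a$ are therefore integers. They are not all equal, because $\varphi\ne0$.
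\end{proof}

\section{Proof of Theorem \ref{main}}

Take $\psi$ from Proposition \ref{integral}. After translating and dividing, we may assume that its values have minimum $0$ and greatest common divisor $1$. Let $\ell$ be their maximum.

\subsection*{Step 1: $A$ lies in a progression with $\ell+1$ terms}
The space $K$, and the property of $\psi$ in Proposition \ref{integral}, are defined by linear algebra over $\Q(g)$. Any two generic triples correspond under an isomorphism of their coefficient fields. So the same $\psi$ works for every generic triple.

Fix $a_1,a_2\in A$ with $\psi(a_1)\not\equiv\psi(a_2)\pmod p$. For any $a_3\in A$, apply Proposition \ref{unique}(b) to a generic triple in $U_F$ with leading exponents $a_1,a_2,a_3$. It shows that $\psi\bmod p$ is affine on $\{a_1,a_2,a_3\}$. Hence there are $\alpha\ne0$ and $\beta$ in $\Zp$ with
\[
\psi(a)\equiv\alpha a+\beta\pmod p\qquad\text{for all }a\in A .
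\]
In particular $\psi$ is injective, and $A\subset\{\alpha^{-1}(j-\beta):0\le j\le\ell\}$.

\subsection*{Step 2: the relations of $g$ lift to polynomial identities}
Define linear maps
\[
\pi:U\to L[Y],\quad X^a\mapsto Y^{\psi(a)},\qquad\qquad \Psi:U\to U,\quad X^a\mapsto\psi(a)X^a .
\]
By Step 1, $\pi$ is injective. Let $R=R(g,U)$. We claim that the polynomial $\Theta(v)=\pi g\cdot\pi v$ is zero for every $v\in R$.

First we show that
\begin{equation}\label{leibniz}
\Psi g\cdot v+g\cdot\Psi v=0\qquad(v\in R).
\end{equation}
The space $R$ is spanned by triples in $U_F$. For such a triple the left side lies in $\cA_F$, and it vanishes at $1$ by \eqref{tangent}. Evaluation at $1$ is injective on $\cA_F$, so \eqref{leibniz} holds.

Choose a derivation $\delta$ of $L$ with $\delta g=\Psi g$. Applying $\delta$ to $g\cdot v=0$ and subtracting \eqref{leibniz}, we see that $\delta v-\Psi v\in R$ for all $v\in R$. The derivation $\delta-Y\frac{d}{dY}$ of $L[Y]$ sends $\pi x$ to $\pi(\delta x-\Psi x)$, so it kills $\pi g$. Therefore
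\[
Y\frac{d}{dY}\Theta(v)=\delta\,\Theta(v)-\Theta(\delta v-\Psi v)\qquad(v\in R).
\]
Every $\Theta(v)$ vanishes at $Y=1$. If all of them are divisible by $(Y-1)^j$, where $j\ge1$, this identity shows that their derivatives are too. Then all of them are divisible by $(Y-1)^{j+1}$. By induction they are all zero, as claimed.

Writing $\widetilde U=\pi U$, we conclude that
\begin{equation}\label{upper}
\dim\spn{\pi g}\widetilde U\le3k-N\le|A+A| .
\end{equation}

\subsection*{Step 3: the bound on $\ell$}
This step is Castelnuovo's argument. The map $Y\mapsto(Y^{\psi(a)})_{a\in A}\in\mathbb P^{k-1}$ is injective on $\C^*$, and the closure of its image is an irreducible nondegenerate curve of degree $\ell\ge k-1$. By the general position theorem, some $h_1\in\widetilde U$ has $\ell$ distinct nonzero complex roots, any $k-1$ of which impose independent conditions on $\widetilde U$.

Choose $\min(\ell,2k-3)$ of these roots, and split them into sets $S_1$ and $S_2$ with $|S_1|=k-2$ and $|S_2|\le k-1$. Choose $h_2\in\widetilde U$ that vanishes on $S_1$ and nowhere on $S_2$, and put $h_3=1\in\widetilde U$. On $S_1\cup S_2$, the space $h_2\widetilde U$ gives every function that vanishes on $S_1$, and $h_3\widetilde U$ takes arbitrary values on $S_1$. The space $h_1\widetilde U$ has dimension $k$ and vanishes on $S_1\cup S_2$. Hence
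\[
\dim\spn h\widetilde U\ge k+\min(\ell,2k-3).
\]
The coefficients of $\pi g$ are algebraically independent, so the same lower bound holds for $\dim\spn{\pi g}\widetilde U$. By \eqref{upper},
\[
k+\min(\ell,2k-3)\le2k-1+r\le3k-4 .
\]
The minimum must therefore be $\ell$, and $\ell+1\le k+r$. With Step 1, this proves Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{few}}

We use the following consequence of \cite[Theorem $8'$]{BLT2}. For each $\eta>0$ there is $c_1$ such that every finite subset $A$ of an abelian group has subsets $A^*,B^*$ of size at least $(1-\eta)|A|$, and a set $T\subset B^*$ with $|T|\le c_1$, for which
\[
|A^*+T|\ge\min\bigl((1-\eta)|A^*+B^*|,\ 4|A^*|,\ 4|B^*|\bigr).
\]
Take $\eta=\varepsilon/20$, and let $c$ be large in terms of $\varepsilon$. Since $|A+T|<3k$, the minimum is its first term, and $|A^*+B^*|\le4k$.

Put $A_0=A^*\cap B^*$, so that $|A_0|\ge(1-0.1\varepsilon)k$. For $x,y\in A$, the set $S=A_0\cup\{x,y\}$ satisfies
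\[
|S+S|\le|A+(T\cup\{x,y\})|+\eta|A^*+B^*|\le(3-0.8\varepsilon)k\le3|A_0|-4 .
\]
By Theorem \ref{main}, $S$ lies in a progression with at most $(2-0.7\varepsilon)k+1$ terms.

All these progressions have the same difference up to sign. Indeed, take two of them, and let $\phi,\phi':A_0\to\Z$ record positions in each. Both progressions have fewer than $p/2$ terms, so $\phi$ and $\phi'$ are Freiman isomorphisms onto their images. The set $\{(\phi(a),\phi'(a)):a\in A_0\}\subset\Z^2$ thus has at most $3|A_0|-4$ sums. By Freiman's lemma \cite[Lemma 1.14]{Fr}, it lies on a line. By counting, $A_0$ contains two consecutive terms of each progression, so the line has slope $\pm1$.

After a dilation, then, any two elements of $A$ lie together with $A_0$ in an interval with at most $(2-0.7\varepsilon)k+1$ terms. Since $p\ge15k$, we may translate $A$ and regard it as a set of integers with minimum $0$ and maximum $\ell\le(2-0.7\varepsilon)k$. This does not change the size of any $A+T$.

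The image $\bar A$ of $A$ in $\Z/\ell\Z$ has $k-1$ elements. Every residue has at least $2(k-1)-\ell\ge\varepsilon k/4$ representations in $\bar A+\bar A$. So it lies in $\bar A+b$ with probability at least $\varepsilon/4$, for a uniformly random $b\in\bar A$. Hence there is $T'\subset A$, of size bounded in terms of $\varepsilon$, such that $A+T'$ meets at least $(\ell+1-k)/(1+\varepsilon)$ of the residue classes outside $\bar A$. The $2k-1$ elements of $A+\{0,\ell\}$ all have residues in $\bar A$. Applying the hypothesis to $T'\cup\{0,\ell\}$ gives $\ell+1-k\le(1+\varepsilon)r$. \qed

\end{document}
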